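\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Main Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{simplified}{Main Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\eL}{\mathord{\equiv_L}}
\newcommand{\wH}{\widetilde{H}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Autf}{Autf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Core}{Core}
\DeclareMathOperator{\tp}{tp}

\begin{document}

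\title{The possible Borel cardinalities of Lascar strong types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Borel cardinalities Lascar equivalence can have on a complete type or a KP strong type of a countable theory. Such a relation is smooth, or bi-reducible with $\E_0$, or not classifiable by countable structures, and it reduces to an action of a Polish group unless $\E_1$ reduces to it. This refutes a conjecture of Krupi\'nski, Pillay and Solecki. We also characterize the Lascar groups of countable theories.
\end{abstract}
\maketitle

\section{Introduction}

Two tuples have the same \emph{Lascar strong type} ($\equiv_L$) if no bounded invariant equivalence relation separates them, and the same \emph{KP strong type} ($\equiv_{KP}$) if no bounded type-definable one does. The KP strong types form a compact Hausdorff space, while the Lascar strong types need not. For a countable theory, Krupi\'nski, Pillay and Solecki \cite{KPS} measured the latter quotient by its Borel cardinality. Their first conjecture was settled by Kaplan, Miller and Simon:

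\begin{fact}\label{fac:KMS}\cite{KMS}
Let $T$ be countable, and let $Y$ be a pseudo $G_\delta$ set of countable tuples, closed under $\equiv_L$. If some Lascar strong type in $Y$ has infinite diameter, then $\eL\rest Y$ is not smooth.
\end{fact}

This was extended to other bounded invariant equivalence relations in \cite{KM,KR16} and, on a complete type, to all of them in \cite{KPR}. Krupi\'nski and Rzepecki \cite{KR} then presented the Lascar group as a quotient of a compact Polish group, in a way that preserves Borel cardinality under NIP. What happens beyond non-smoothness remained unclear. The examples in \cite{KPS} give $\E_0$ and $\ell^\infty$, and \cite{KR} records as open whether any other non-smooth value occurs. On the other hand, Conjecture 2 of \cite{KPS} predicts that every non-smooth $K_\sigma$ equivalence relation occurs on some KP strong type.

We show that the truth lies strictly in between.

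\begin{simplified}[Simplified version]
Let $X$ be a KP strong type of a countable theory. Then exactly one of the following holds for $\eL\rest X$: it is trivial; it is bi-reducible with $\E_0$; it reduces to an action of a Polish group but is not classifiable by countable structures; $\E_1$ reduces to it.
\end{simplified}

Main Theorem \ref{B} describes exactly which Borel cardinalities occur, and Main Theorem \ref{C} does the same for Lascar groups.

Here is an outline of the method. The Ellis group construction of \cite{KPR,KR} turns $\equiv_L$ into the coset relation of a subgroup $H$ of a compact group. We then prove that either $\E_1$ embeds or the normal core of $H$ is Polishable. This is modelled on Solecki's dichotomies for ideals and abelian groups \cite{So99,So09}. The new difficulty is conjugation, which we control using the density of the core. Hjorth's local orbits \cite{Hj} split the Polishable case into a turbulent case and a locally compact one, and in the latter normality forces polynomial growth.

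For the converse we build a theory from trees whose edges and turns are labelled by group elements. The labelling was suggested by Rolli's quasimorphisms on free groups \cite{Ro}. The connection between quasi-homomorphisms and the Lascar group is due to Hrushovski \cite{Hr}.

\subsubsection*{Organization of the paper}
The rest of this section gives the background and the precise statements. Section \ref{sec:dst} concerns compact groups and uses no model theory. Section \ref{sec:class} proves Main Theorem \ref{A}. Section \ref{sec:converse} constructs the theories needed for Main Theorems \ref{B} and \ref{C}.

\subsection{Model-theoretic preliminaries}
Theories are complete and countable, tuples are countable, and $\C$ is a monster model. The \emph{Lascar distance} $d$ is the graph distance for the relation of lying on a common infinite indiscernible sequence, and $a\equiv_L b$ iff $d(a,b)<\infty$. The group $\Autf(\C)$ is generated by the automorphisms that fix some small model pointwise, and its orbits are the Lascar strong types. The \emph{Lascar group} is $\Gal_L(T)=\Aut(\C)/\Autf(\C)$.

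Let $m$ enumerate a countable model $M$, and put $S_m(M)=\{\tp(\sigma m/M)\mid\sigma\in\Aut(\C)\}$. For $q=\tp(\sigma m/M)$ write $[q]=\sigma\Autf(\C)$. This identifies $\Gal_L(T)$ with $S_m(M)/\eL$ and gives it a topology and a Borel cardinality. The closure of the identity is $\Gal_0(T)$.

A symmetric formula $\theta(x,y)$ is \emph{thick} if there is $k$ such that every sequence of $k$ tuples has two terms satisfying $\theta$. We write $\theta^n$ for the $n$-fold composition.

\begin{fact}\label{fac:basic}(See \cite{Zi,KMS}.)
\begin{enumerate}
\item $d(a,b)\le n$ iff $\theta^n(a,b)$ holds for every thick $\theta$.
\item The orbits of $\Gal_0(T)$ on Lascar strong types are the KP strong types.
\item If one Lascar strong type in a complete type $p$ has finite diameter, then $\equiv_L$ and $\equiv_{KP}$ agree on $p$.
\end{enumerate}
\end{fact}

Let $c$ enumerate $\C$, and let $EL$ be the Ellis semigroup of the flow $(\Aut(\C),S_c(\C))$. Let $\pi:EL\to S_m(M)$ be the continuous map sending $\eta$ to the restriction of $\eta(\tp(c/\C))$. Fix a minimal left ideal $\mathcal M$ and an idempotent $u\in\mathcal M$. The group $u\mathcal M$ carries the $\tau$-topology, whose closure operator is $A\mapsto(u\circ A)\cap u\mathcal M$. Its largest Hausdorff quotient $\widehat G=u\mathcal M/H(u\mathcal M)$ is a compact group.

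\begin{fact}\label{fac:KPR}\cite[Section 2]{KPR}
The map $\eta\mapsto[\pi(\eta)]$ is a semigroup homomorphism. It induces an epimorphism $\widehat G\to\Gal_L(T)$, which maps the closure of its kernel onto $\Gal_0(T)$.
\end{fact}

\subsection{Preliminaries on Borel equivalence relations}
We write $\le_B$ and $\sim_B$ for Borel reducibility and bi-reducibility. The relations $\E_0$ and $\E_1$ are eventual equality on $2^\omega$ and on $(2^\omega)^\omega$. Every non-smooth Borel equivalence relation is $\ge_B\E_0$ \cite{HKL}. A relation is \emph{classifiable} (by countable structures) if it Borel reduces to isomorphism of countable structures. Every countable Borel equivalence relation is classifiable. For $H\le G$, we also use $G/H$ to denote the relation $g^{-1}g'\in H$ on $G$. We often use that a $K_\sigma$ relation between Polish spaces has a Borel uniformization \cite[18.18]{Ke}.

\begin{fact}\label{fac:dst}\
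\begin{enumerate}
\item \cite{KL} $\E_1$ does not Borel reduce to the orbit relation of a Borel action of a Polish group.
\item \cite{Hj} Let $w(n)>0$, $w(n)\to0$ and $\sum w(n)=\infty$. Let $E_w$ be the relation $\sum_{n\in x\triangle y}w(n)<\infty$ on $2^\omega$. It is turbulent, so every Borel homomorphism from $E_w$ to a classifiable relation maps a comeager set into one class.
\item \cite{Ke92} For a Borel right action of a locally compact Polish group, there are a Borel set $D$ meeting every orbit and a neighbourhood $U$ of $1$ with $yU\cap D=\{y\}$ for all $y\in D$.
\item \cite{BY}, \cite[Theorem 1.10]{CJMST} Consider an increasing sequence of Borel graphs, in each of which the size of the $r$-balls is bounded by a polynomial in $r$. The connectedness relation of their union is hyperfinite, and hence $\le_B\E_0$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fac:lc}\
\begin{enumerate}
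\item \cite{Mac} A standard Borel group with a non-zero $\sigma$-finite left-invariant measure has a locally compact Polish group topology generating its Borel sets.
\item \cite{GM} A compactly generated locally compact group with relatively compact conjugacy classes has a compact normal subgroup with abelian quotient. In particular it has polynomial growth.
\end{enumerate}
\end{fact}

\subsection{Context}
Let $Y$ be closed under $\equiv_L$, let $M$ be a countable model, and put $Y_M=\{\tp(a/M)\mid a\in Y\}$. We call $Y$ \emph{pseudo $G_\delta$} if $Y_M$ is $G_\delta$. Complete types and KP strong types are examples. Lascar equivalence induces a $K_\sigma$ relation on the space of types over $M$, and $\eL\rest Y$ denotes its restriction to $Y_M$. Up to $\sim_B$ this does not depend on $M$ \cite{KPS,KMS}.

\begin{defn}\label{def:nbc}
A subgroup $H$ of a compact metrizable group $G$ is \emph{normal-by-compact} if there are a compact metrizable group $L$ and a $K_\sigma$ subgroup $\wH\le L\times G$ such that $\wH$ projects onto $L$ and onto $H$, and $N_0=\{g\mid(1,g)\in\wH\}$ is normal in $G$.
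\end{defn}

Examples are the $K_\sigma$ normal subgroups and their products with closed subgroups. By the Baire category theorem, some compact subset of $\wH$ already projects onto $L$.

\subsection{Results}

\begin{mainthm}\label{A}
Let $p$ be a complete type over $\emptyset$ in a countable theory, and let $Y\subseteq p(\C)$ be a non-empty pseudo $G_\delta$ set closed under $\equiv_L$. Exactly one of the following holds, and which one depends only on $p$.
\begin{enumerate}
\item $\equiv_L$ agrees with $\equiv_{KP}$ on $p$, so $\eL\rest Y$ is smooth.
\item $\eL\rest Y\sim_B\E_0$.
\item $\eL\rest Y$ Borel reduces to the orbit relation of a continuous action of a Polish group, but is not classifiable by countable structures.
\item $\E_1\le_B\eL\rest Y$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{B}
The Borel cardinalities of $\equiv_L$ on complete types of countable theories are exactly those of the relations $G/H$, where $G$ is a compact metrizable group and $H$ is normal-by-compact. For KP strong types the same holds with $H$ also required to be dense.
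\end{mainthm}

\begin{mainthm}\label{C}
The Lascar groups of countable theories are exactly the groups $G/N$, where $G$ is a compact metrizable group and $N$ is a $K_\sigma$ normal subgroup. This holds both up to isomorphism of topological groups and up to Borel bi-reducibility.
\end{mainthm}

That every Lascar group has this form as a topological group is the main theorem of \cite{KR}.

\begin{cor}
For every $F_\sigma$ ideal $I$ on $\omega$ containing the finite sets, $2^\omega/I$ is the Borel cardinality of $\equiv_L$ on some KP strong type. In particular $\E_1$ and the relations $E_w$ occur, and so do all four cases of Main Theorem \ref{A}.
\end{cor}
\begin{proof}
$I$ is a dense $K_\sigma$ subgroup of $(\mathbb Z/2)^\omega$.
\end{proof}

\begin{cor}
Conjecture 2 of \cite{KPS} is false. The orbit relation $E$ of the shift action of the free group $F_2$ on $2^{F_2}$ is $K_\sigma$ and non-smooth, but is not bi-reducible with $\eL\rest Y$ for any pseudo $G_\delta$ set $Y$ closed under $\equiv_L$ in any countable theory.
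\end{cor}
\begin{proof}
Suppose it is. By ergodicity of the product measure, the reduction of $E$ sends a conull set into a single complete type $p$. The relation $\eL\rest(Y\cap p(\C))$ reduces to $E$, so it is classifiable, and by Main Theorem \ref{A} it reduces to $\E_0$. But $E$ is not hyperfinite on any conull set, because $F_2$ is not amenable.
\end{proof}

\begin{rem}
If $Y$ meets uncountably many complete types, Main Theorem \ref{A} applies to each of them, and the lower bounds pass to $Y$. We do not prove that the upper bounds in (2) and (3) can be chosen uniformly in the type.
\end{rem}

\section{Descriptive set theoretic lemmas}\label{sec:dst}

In this section $G$ is a compact group with a compatible bi-invariant metric, $|g|$ is the distance from $g$ to $1$, and $H$ is a $K_\sigma$ subgroup. We write $[x,y]=xyx^{-1}y^{-1}$, $X^G=\bigcup_g gXg^{-1}$ and $\Core(H)=\bigcap_g gHg^{-1}$. A set $X$ is \emph{invariant} if $X^G=X$. A \emph{piece} of a space is a non-empty open subset of it.

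\subsection{Embedding $\E_1$}

\begin{defn}
A \emph{probe} into $H$ is a continuous map $\zeta:Z\to H$, where $Z$ is non-empty, compact and metrizable. A compact set $F\subseteq G$ is \emph{big} (for $H$) if for every such probe there are a piece $O$ of $Z$ and $a,b\in G$ with $a\zeta(O)b\subseteq F$. Otherwise $F$ is \emph{small}. We call $H$ \emph{$\sigma$-small} if it is covered by countably many sets that are small for $H$.
\end{defn}

Two-sided translates of big sets are big.

\begin{thm}\label{thm:E1}
If $H$ is $\sigma$-small and $Y\subseteq G$ is comeager, then there is a continuous injective reduction of $\E_1$ to $G/H$ with values in $Y$.
\end{thm}
\begin{proof}
Let $H\subseteq\bigcup_nF_n$, where $1\in F_0$ and the probe $\zeta_n$ witnesses that $F_n$ is small. Define a probe $\xi_j:X_j\to H$ on the product of the first $j+1$ domains by $\xi_j(z_0,\dots,z_j)=\zeta_0(z_0)\cdots\zeta_j(z_j)$. Varying only $z_n$, we see that
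\begin{equation}\label{eq:nwd}
\{z\in X_j\mid a\xi_j(z)b\in F_n\}\text{ is nowhere dense whenever }n\le j\text{ and }a,b\in G.
\end{equation}
This persists if we replace $X_j$ by the closure of a piece and translate $\xi_j$ by an element of $H$. So we may assume that $|\xi_j|\le2^{-j}$.

To a point $(g,(f_j)_j)$ of the Polish space $G\times\prod_jC(2^\omega,X_j)$ associate the continuous map
\[
\phi(x)=g\cdot\lim_{j\to\infty}\xi_j(f_j(x_j))\cdots\xi_1(f_1(x_1))\,\xi_0(f_0(x_0)),\qquad x\in(2^\omega)^\omega .
\]
If $x\mathrel{\E_1}y$, then $\phi(x)^{-1}\phi(y)\in H$. For $n\le j$, $i<\omega$ and a dense open $W\subseteq G$, consider the conditions
\begin{enumerate}
\item[(i)] $\phi(x)^{-1}\phi(y)\notin F_n$ whenever $x_j\rest i\ne y_j\rest i$;
\item[(ii)] $\phi(x)\in W$ for all $x$.
\end{enumerate}
By compactness they are open. They are also dense. Indeed, every piece of the parameter space contains a point where, for some $k>i,j$, the maps $f_l$ are constant for $l\ge k$ and depend only on the first $k$ digits for $l<k$. Regard $g$ and the values $f_l(s)$, for $l<k$ and $s\in2^k$, as independent variables. Then (i) is a finite conjunction, and in each conjunct the variable $f_j(y_j\rest k)$ occurs exactly once. By \eqref{eq:nwd}, each conjunct defines a dense open set. For (ii), use the variable $g$ in the same way.

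So a generic $\phi$ satisfies all instances of (i) and takes values in $Y$. It is injective because $1\in F_0$. If $x_j\neq y_j$ for infinitely many $j$, then $\phi(x)^{-1}\phi(y)$ lies in no $F_n$.
\end{proof}

\subsection{Polishability}
In this subsection we assume that $H$ is not $\sigma$-small and that $N=\Core(H)$ is dense in $G$. For non-empty compact $F,F'\subseteq G$, put
\[
D(F',F)=\{\beta\in G\mid F'\beta\subseteq F\},\qquad \Delta(F',F)=D(F',F)^{-1}D(F',F).
\]
Then $\Delta(F',F)\subseteq F^{-1}F$ and $D(F'',F')D(F',F)\subseteq D(F'',F)$. For a probe $\zeta$ and a piece $O$, put $A(\zeta,O)=(\zeta(O)^{-1}\zeta(O))^G$.

\begin{lem}\label{lem:absorb}\
\begin{enumerate}
\item There is a non-empty compact $F^*\subseteq H$ all of whose pieces have big closure.
\item If $F$ is big and $\eta$ is a probe into $H$, then there are a big $F'$, a piece $O$ and $b\in G$ with $b^{-1}\eta(O)^{-1}\eta(O)b\subseteq\Delta(F',F)$.
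\end{enumerate}
\end{lem}
\begin{proof}
(1) Take a compact subset of $H$ that is not covered by countably many small sets, and remove all its pieces that are so covered.

(2) The probe $(f,y)\mapsto f\eta(y)$, with $f\in F^*$, gives pieces $O^*,O$ and $a,b\in G$ with $aO^*\eta(O)b\subseteq F$. Put $F'=a\overline{O^*}$. Then $\eta(O)b\subseteq D(F',F)$.
\end{proof}

The lemma gives no control over the conjugator $b$. The next lemma handles all conjugators at once, at the cost of a commutator, which is absorbed by a second big set.

\begin{lem}\label{lem:step}
Let $F_1,F_2$ be big and let $\zeta:Z\to N$ be a probe. There are big $F_1',F_2'$ and a piece $O$ of $Z$ such that, with $\Delta_i=\Delta(F_i',F_i)$,
\[
A(\zeta,O)\subseteq(\alpha_1^{-1}\Delta_1\alpha_1)(\alpha_2^{-1}\Delta_2\alpha_2)\qquad\text{for all }\alpha_1,\alpha_2\in G.
\]
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:absorb}(2) to $F_2$ and the probe $(g,z)\mapsto g\zeta(z)g^{-1}$. We get $F_2'$, a piece $O$ and an open ball $V\subseteq G$, of radius $\varepsilon$ say, such that
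\begin{equation}\label{eq:V}
yty^{-1}\in\Delta_2\qquad\text{for all }y\in V\text{ and }t\in\zeta(O)^{-1}\zeta(O).
\end{equation}

Choose an $\varepsilon/2$-dense set $e_1,\dots,e_r\in N$, and $\rho>0$ with $8r\rho<\varepsilon$. Apply Lemma \ref{lem:absorb}(2) to $F_1$ and the probe
\[
\eta(g_1,\dots,g_r)=[e_1,g_1]\cdots[e_r,g_r],
\]
where each $g_i$ ranges over the closure of the open $\rho$-ball around $1$. We get $F_1'$, a piece and a conjugator $b$. Fix a point $\bar g$ and $\delta>0$ such that $\bar g$ lies in this piece and stays in it when any one coordinate $g_i$ is replaced by $sg_i$ with $|s|<\delta$. If $\bar g'$ is the new point and $q_i=\prod_{k>i}[e_k,g_k]$, then
\[
\eta(\bar g)^{-1}\eta(\bar g')=q_i^{-1}[g_ie_ig_i^{-1},s]\,q_i .
\]
Put $c_i=(q_ib)^{-1}g_ie_ig_i^{-1}(q_ib)$. It follows that
\begin{equation}\label{eq:comm}
[c_i,s]\in\Delta_1\qquad\text{for all }i\le r\text{ and }|s|<\delta .
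\end{equation}
Since $|q_i^{-1}g_i|\le2r\rho$, the element $c_i$ is within $4r\rho$ of $b^{-1}e_ib$. So the $c_i$ are $\varepsilon$-dense. Shrink $O$ so that $|t|<\delta$ for all $t\in\zeta(O)^{-1}\zeta(O)$.

Now take such a $t$, and $x,\alpha_1,\alpha_2\in G$. Choose $i$ so that $c=\alpha_1^{-1}c_i\alpha_1$ satisfies $\alpha_2c^{-1}x\in V$, and put $s=c^{-1}xtx^{-1}c$. Then $xtx^{-1}=[c,s]\,s$. By \eqref{eq:comm} we have $\alpha_1[c,s]\alpha_1^{-1}\in\Delta_1$, and by \eqref{eq:V} we have $\alpha_2s\alpha_2^{-1}\in\Delta_2$.
\end{proof}

\begin{prop}\label{prop:sum}
Let $F_1,F_2$ be big, and let $\zeta_0,\zeta_1,\dots$ be probes into $N$. There are pieces $O_j$ such that for all $n$,
\[
A(\zeta_0,O_0)\cdots A(\zeta_n,O_n)\subseteq F_1^{-1}F_1F_2^{-1}F_2 .
\]
\end{prop}
\begin{proof}
Put $F_i^0=F_i$. Obtain $F_1^{n+1},F_2^{n+1}$ and $O_n$ by applying Lemma \ref{lem:step} to $F_1^n,F_2^n$ and $\zeta_n$, and put $A_n=A(\zeta_n,O_n)$. We show by induction that $A_0\cdots A_{n-1}\subseteq\Delta(F_1^n,F_1)\Delta(F_2^n,F_2)$. For $n=0$ the product is $\{1\}$.

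Let $\sigma=\beta_1^{-1}\beta_1'\beta_2^{-1}\beta_2'$ with $\beta_i,\beta_i'\in D(F_i^n,F_i)$, and let $t\in A_n$. As $A_n$ is invariant, $\sigma t=\beta_1^{-1}\beta_1'\,t'\,\beta_2^{-1}\beta_2'$ for some $t'\in A_n$. Taking $\alpha_1=\beta_1'$ and $\alpha_2=\beta_2$, write
\[
t'=(\beta_1'^{-1}\gamma_1^{-1}\gamma_1'\beta_1')(\beta_2^{-1}\gamma_2^{-1}\gamma_2'\beta_2),\qquad\gamma_i,\gamma_i'\in D(F_i^{n+1},F_i^n).
\]
Then $\sigma t=(\gamma_1\beta_1)^{-1}(\gamma_1'\beta_1')(\gamma_2\beta_2)^{-1}(\gamma_2'\beta_2')$, which has the required form.
\end{proof}

\begin{thm}\label{thm:polish}
$N$ is $K_\sigma$, and it has a Polish group topology finer than the one inherited from $G$. This topology has a neighbourhood basis $\mathcal B$ at $1$ consisting of symmetric invariant sets that are compact in $G$.
\end{thm}
\begin{proof}
Write $H=\bigcup_nK_n$ with $K_n$ compact. If $g\in N$, then by the Baire category theorem there are $n$ and a basic piece $V$ of $G$ with $v^{-1}gv\in K_n$ for all $v\in V$. Conversely, such a $g$ lies in $N$, because $G=VH$. So $N$ is $K_\sigma$.

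We claim that $N$ is not $\sigma$-small. Suppose that $N\subseteq\bigcup_jC_j$, where the probe $\zeta_j$ into $N$ witnesses that $C_j$ is small for $N$. Take pieces $O_j$ from Proposition \ref{prop:sum}, with $F_1=F_2=F^*$. Let $X_j\subseteq O_j$ be the closure of a piece, with $\zeta_j(X_j)$ of diameter at most $2^{-j}$, and fix $y_j\in X_j$. The map
\[
\Phi\big((x_j)_j\big)=\prod_j\zeta_j(y_j)^{-1}\zeta_j(x_j)
\]
is continuous on $\prod_jX_j$. All conjugates of its values lie in the compact set $((F^*)^{-1}F^*)^2\subseteq H$, so it takes values in $N$. By the Baire category theorem, it maps an open box into some $C_j$. Fixing all coordinates but the $j$th contradicts the choice of $\zeta_j$.

So Lemma \ref{lem:absorb} and Proposition \ref{prop:sum} apply with $N$ in place of $H$. Take the corresponding $F^*\subseteq N$, and let $P_k$, for $k<\omega$, be the closures of its basic pieces. Put $D_k=(P_k^{-1}P_k)^G$, and let $\mathcal B$ consist of the finite intersections of the sets $D_kD_l$. These are compact symmetric invariant subsets of $N$, and they include sets of arbitrarily small diameter. Apply Proposition \ref{prop:sum} to $P_k$, $P_l$ and four copies of the inclusion $F^*\to N$. We get
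\[
(D_{k_0}D_{k_1})(D_{k_2}D_{k_3})\subseteq D_kD_l
\]
for suitable $k_0,\dots,k_3$. So each $B\in\mathcal B$ contains $B'B'$ for some $B'\in\mathcal B$. Hence $\mathcal B$ is a neighbourhood basis for a metrizable group topology on $N$, finer than the inherited one.

Let $B\in\mathcal B$. Since each $P_k$ is big, every non-empty compact $Z\subseteq N$ has a piece $O$ with $O^{-1}O\subseteq B$. (For an intersection, shrink the piece finitely many times.) So nothing is left of $Z$ after removing the pieces that are covered by countably many translates of $B$. Hence $N$ is separable.

Finally, a Cauchy sequence $(g_n)$ converges in $G$ to some $g$. Each $B\in\mathcal B$ is closed in $G$, so $g_n^{-1}g\in B$ for large $n$. Thus $g\in N$, and $g_n\to g$ in the new topology.
\end{proof}

\subsection{Turbulence}
Keep the assumptions of the previous subsection, and give $N$ the topology of Theorem \ref{thm:polish}. Since $\mathcal B$ consists of invariant sets, this topology is given by a complete conjugation-invariant norm $\|\cdot\|$.

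\begin{thm}\label{thm:turb}
If $N$ is not locally compact, then $G/H$ is not classifiable on any comeager Borel set $Y=YH$.
\end{thm}
\begin{proof}
For $B\in\mathcal B$ and $r>0$, let $\mathcal O(B,r)$ be the set of endpoints of walks $1=w_0,\dots,w_\ell$ with $w_i^{-1}w_{i+1}\in B$ and $|w_i|<r$ for all $i$. This set is invariant.

We claim that it is not contained in a $G$-compact subset of $H$. Otherwise its closure $Z$ in $G$ is an invariant subset of $H$, so $Z\subseteq N$. Given $B'\in\mathcal B$, take a piece $O$ of $Z$ with $O^{-1}O\subseteq B'$, and pick $w\in O\cap\mathcal O(B,r)$. If $v\in B$ and $|v|$ is small enough, then $wv\in O$, so $v\in B'$. Thus a sequence in $B$ that tends to $1$ in $G$ also tends to $1$ in $N$. So the two topologies agree on any $B_1\in\mathcal B$ with $B_1B_1\subseteq B$. This makes $N$ locally compact, and the claim follows.

Write $H$ as an increasing union of non-empty $G$-compact sets $K_j$. By the claim, there are walks $1=w_0^j,\dots,w_{\ell_j}^j$ in $N$ with
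\[
\|(w_i^j)^{-1}w_{i+1}^j\|\le2^{-j},\qquad|w_i^j|<2^{-j},\qquad w_{\ell_j}^j\notin K_j^{-1}K_j .
\]
Split $\omega$ into consecutive intervals $I_j$ of length $\ell_j$, and put $w(n)=2^{-j}$ for $n\in I_j$. Define a continuous map $\phi:2^\omega\to G$ by
\[
\phi(x)=\lim_j\phi_j(x),\qquad\phi_j(x)=w^0_{|x\cap I_0|}\cdots w^j_{|x\cap I_j|}.
\]
The $\|\cdot\|$-distance between the terms $j-1$ and $j$ of the sequence $\phi_j(y)\phi_j(x)^{-1}$ is at most $2^{-j}|(x\triangle y)\cap I_j|$. So if $x\mathrel{E_w}y$, this sequence converges in $N$. As $N$ is normal, $\phi$ is a homomorphism from $E_w$ to $G/H$.

Each set $\phi^{-1}(gK_n)$ is nowhere dense. Indeed, for large $j$ a given piece of $2^\omega$ contains points $x,y$ that agree below $I_j$, vanish above $I_j$, and satisfy $x\cap I_j=\emptyset$ and $I_j\subseteq y$. For these, $\phi(x)^{-1}\phi(y)=w^j_{\ell_j}\notin K_n^{-1}K_n$. So the preimage of every coset is meager, and in particular $\sum w(n)=\infty$.

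By the Kuratowski--Ulam theorem, there is $g\in G$ with $g\phi(x)\in Y$ for an $E_w$-invariant comeager set of $x$. Fact \ref{fac:dst}(2) now shows that $(G/H)\rest Y$ is not classifiable.
\end{proof}

\subsection{Upper bounds}
Assume in addition that $H$ is normal-by-compact. Replacing $\wH$ by $\wH\cdot(1\times N)$, we may assume that $N_0=N$. Fix a Borel map $\sigma:L\to G$ with $(l,\sigma(l))\in\wH$ for all $l$.

\begin{prop}\label{prop:orbit}
$G/H$ Borel reduces to the orbit relation of a continuous action of a Polish group.
\end{prop}
\begin{proof}
Let $L^0(L,\cdot)$ denote the measurable maps modulo Haar null sets, with the topology of convergence in measure. The Polish group $L^0(L,N)\rtimes L$ acts continuously on $L^0(L,G)$, by pointwise right multiplication and by left translation of the argument. Send $g\in G$ to the function $f_g(l)=g\sigma(l)$.

If $g'=gh$ with $(l_1,h)\in\wH$, then $f_{g'}(l)=f_g(l_1l)n(l)$, where $n(l)=\sigma(l_1l)^{-1}h\sigma(l)$ is a Borel map into $N$. Conversely, if $f_{g'}(l)\in f_g(l_1l)N$ for even one $l$, then $g^{-1}g'\in H$.
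\end{proof}

\begin{prop}\label{prop:hyp}
If $N$ is locally compact, then $G/H\le_B\E_0$.
\end{prop}
\begin{proof}
Fix $B\in\mathcal B$ that is compact in $N$, and let $c\in N$. Countably many translates of $B$ cover $N$. By the Baire category theorem, the map $g\mapsto gcg^{-1}$ sends a piece of $G$ into one of them. As $G$ is compact and $B$ is invariant, finitely many translates of $B$ cover $c^G$. It follows that every compact subset of $N$ lies in a compact symmetric invariant neighbourhood $Q$ of $1$. By Fact \ref{fac:lc}(2), $Q^r$ is covered by polynomially many left translates of $Q$.

Transport the product of the Haar measures of $L$ and $N$ along $(l,n)\mapsto(l,\sigma(l)n)$. The result is a left-invariant measure $\nu$ on $\wH$. So by Fact \ref{fac:lc}(1), $\wH$ is a locally compact Polish group with left Haar measure $\nu$. By automatic continuity and the open mapping theorem, $N$ with its own topology is a closed subgroup, and $\wH/N\cong L$. Choose a compact symmetric $C\ni1$ with $\wH=NC$. For a compact $S\subseteq\wH$, choose $Q$ as above with $S\cup CC\subseteq QC$. Since $C$ normalizes $Q$, we have $S^r\subseteq Q^{2r}C$. Hence $\nu(S^r)$ grows at most polynomially.

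The relation $G/H$ is the orbit relation of the right action $g\cdot(l,h)=gh$ of $\wH$. Take $D$ and $U$ from Fact \ref{fac:dst}(3). Each orbit meets $D$ in a non-empty countable set, so $G/H\le_B(G/H)\rest D$. Let $U_1$ be a compact neighbourhood of $1$ with $U_1U_1^{-1}\subseteq U$, and exhaust $\wH$ by compact symmetric sets $U_1\subseteq S_0\subseteq S_1\subseteq\cdots$. Let $\mathcal G_k$ be the Borel graph on $D$ joining distinct $y,y'$ when $y'\in yS_k$.

Write each point of the $r$-ball around $y$ in $\mathcal G_k$ as $ys$ with $s\in S_k^r$. For distinct points, the sets $sU_1$ are disjoint. So the ball has at most $\nu(S_k^{r+1})/\nu(U_1)$ points. The graphs $\mathcal G_k$ increase, and their union generates $(G/H)\rest D$. Apply Fact \ref{fac:dst}(4).
\end{proof}

\section{The classification}\label{sec:class}

The first proposition is a variant of the main theorem of \cite{KR}. Recording that the graph is $K_\sigma$ is what removes the need for NIP.

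\begin{prop}\label{prop:graph}
There are a compact metrizable group $G$ and an epimorphism $r:G\to\Gal_L(T)$ such that $\{(g,q)\mid r(g)=[q]\}$ is a $K_\sigma$ subset of $G\times S_m(M)$ and $r(\overline{\ker r})=\Gal_0(T)$.
\end{prop}
\begin{proof}
Let $\hat r:\widehat G\to\Gal_L(T)$ be the map of Fact \ref{fac:KPR}. Let $R\subseteq\widehat G\times S_m(M)$ be the closure of the set of pairs $(\eta H(u\mathcal M),\pi(\eta))$ with $\eta\in u\mathcal M$.

Suppose that $(g,q)\in R$, and take a witnessing net $\eta_i$ that converges in $EL$ to some $\eta$. If $A$ is the range of a subnet, then $\eta\in u\circ A$, so $u\eta\in(u\circ A)\cap u\mathcal M$. Thus $\eta_i\to u\eta$ in the $\tau$-topology, and $g=u\eta H(u\mathcal M)$. Therefore $\hat r(g)=[\pi(u\eta)]=[\pi(\eta)]=[q]$.

The section $R_1$ is closed in a metrizable space, so $R_1=\bigcap_nW_n$ with $W_n$ open. Each set $\{g\mid R_g\subseteq W_n\}$ is a neighbourhood of $1$, so it contains a closed normal subgroup $G_n$ with metrizable quotient. For $g\in\bigcap_nG_n$ we have $\emptyset\ne R_g\subseteq R_1$, so $\hat r(g)=1$. Hence $\hat r$ induces an epimorphism $r$ on $G=\widehat G/\bigcap_nG_n$. Its graph is the composition of the image of $R$ with the $K_\sigma$ relation $\equiv_L$. The last assertion is inherited from Fact \ref{fac:KPR}.
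\end{proof}

In particular $\ker r$ is $K_\sigma$. Uniformizing the graph in both directions gives $\Gal_L(T)\sim_BG/\ker r$.

Fix a tuple $a$ with type $p$, and let $H\le G$ be the stabilizer of $[a]_L$. Put $G_1=\overline{\ker r}$ and $H_1=H\cap G_1$.

\begin{prop}\label{prop:rep}\
\begin{enumerate}
\item $H$ is normal-by-compact in $G$. The group $H_1$ is normal-by-compact in $G_1$ and has dense core.
\item Let $Y\subseteq p(\C)$ be pseudo $G_\delta$ and closed under $\equiv_L$. Then $Y'=\{g\mid r(g)[a]_L\subseteq Y\}$ is $G_\delta$, and $\eL\rest Y\sim_B(G/H)\rest Y'$.
\item $G/H$ Borel reduces to the product of equality on $G$ with $G_1/H_1$.
\item $\eL\rest[a]_{KP}\sim_BG_1/H_1$.
\end{enumerate}
\end{prop}
\begin{proof}
Proposition \ref{prop:graph} holds for every countable model $M$, so we take one containing $a$.

(1) Let $T_a$ be $T$ with $a$ named, and let $r_a:L\to\Gal_L(T_a)$ be given by Proposition \ref{prop:graph} for $T_a$. The image of the natural map $\iota:\Gal_L(T_a)\to\Gal_L(T)$ is the stabilizer of $[a]_L$. Put $\wH=\{(l,g)\mid\iota(r_a(l))=r(g)\}$. The space $S_m(M)$ for $T_a$ is a closed subspace of the one for $T$, and $\wH$ is the composition of the two graphs, so it is $K_\sigma$. It satisfies Definition \ref{def:nbc} with $N_0=\ker r$.

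Take a compact $R\subseteq\wH$ projecting onto $L$, so that $\wH=(1\times N_0)R$. The projection of $\wH\cap(L\times G_1)$ to $L$ equals that of $R\cap(L\times G_1)$, so it is a closed subgroup. Hence $H_1$ is normal-by-compact in $G_1$. Its core contains $N_0$.

(2) The relation $\{(g,\tp(b/M))\mid r(g)[a]_L=[b]_L\}$ is $K_\sigma$, and it projects onto both $G$ and $p(\C)_M$. The complement of $Y'$ is the preimage under this relation of the $K_\sigma$ set $p(\C)_M\setminus Y_M$. Borel uniformizations in the two directions are the required reductions.

(3) The subgroup $G_2=G_1H$ is closed, being the product of $G_1$ with the projection of $R$. Let $s$ be a Borel selector for $G/G_2$, and let $t:G_2\to G_1$ be Borel with $t(k)\in kH$. Then $g\mapsto(s(g),t(s(g)^{-1}g))$ is a reduction.

(4) By Fact \ref{fac:basic}(2), for $Y=[a]_{KP}$ we have $Y'=G_2$. The map $t$ and the inclusion show that $G_2/H\sim_BG_1/H_1$.
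\end{proof}

\begin{proof}[Proof of Main Theorem \ref{A}]
The four cases are mutually exclusive, by Fact \ref{fac:dst}(1) and because $\E_0$ is classifiable and non-smooth. Assume that (1) fails. By Facts \ref{fac:basic}(3) and \ref{fac:KMS}, we have $\E_0\le_B\eL\rest Y$.

Take $a\in Y$. The set $Y_1=Y'\cap G_1$ is a $G_\delta$ union of cosets of $H_1$. It contains $H_1$, so it is comeager in $G_1$. By Proposition \ref{prop:rep},
\[
(G_1/H_1)\rest Y_1\ \le_B\ \eL\rest Y\ \le_B\ \eL\rest p(\C)\ \le_B\ (=_G)\times G_1/H_1 .
\]
We apply Section \ref{sec:dst} to $H_1\le G_1$. If $H_1$ is $\sigma$-small, then Theorem \ref{thm:E1} gives (4). Otherwise the core of $H_1$ is a Polish group, by Theorem \ref{thm:polish}. If it is locally compact, then Proposition \ref{prop:hyp} gives (2), since $(=_G)\times\E_0\le_B\E_0$. If it is not, then Theorem \ref{thm:turb} and Proposition \ref{prop:orbit} give (3).

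In each case the same alternative holds for $Y$ and for $p(\C)$, so it depends only on $p$.
\end{proof}

\section{The converse}\label{sec:converse}

Let $G$, $H$, $L$, $\wH$ and $N_0$ be as in Definition \ref{def:nbc}.

\begin{lem}
A $K_\sigma$ subgroup $\Gamma$ of a compact metrizable group is generated by a compact set.
\end{lem}
\begin{proof}
Use a bi-invariant metric of diameter less than $1$. Write $\Gamma=\bigcup_nK_n$ with $K_n$ compact, and put $B_n=\{\gamma\in\Gamma\mid|\gamma|<2^{-n}\}$. Choose finite $F_n\subseteq B_n$ with $B_n\subseteq F_nB_{n+1}$. Let $K_n'$ be the set of $\gamma\in(F_0\cdots F_{n-1})^{-1}K_n$ with $|\gamma|\le2^{-n}$. Then $K_n\subseteq F_0\cdots F_{n-1}K_n'$, and $\{1\}\cup\bigcup_n(F_n\cup K_n')$ is compact.
\end{proof}

So we can fix a compact symmetric set $R\ni1$ that generates $\wH$ and projects onto $L$. Let $A$ be its projection to $G$, and put $K=\{g\mid(1,g)\in R^3\}^G$. Then $H=\bigcup_nA^n$, and $K$ is a compact symmetric invariant subset of $N_0$.

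\subsection{Labelled trees}

\begin{defn}
A \emph{labelled tree} is a non-empty finite tree with the following data.
\begin{enumerate}
\item Each vertex has one of two colours, \emph{plain} or \emph{marked}.
\item Each ordered pair of adjacent vertices has a \emph{gain} $c(u,v)\in G$, with $c(v,u)=c(u,v)^{-1}$.
\item Each path $u,v,w$ has a \emph{turn} $(\lambda(u,v,w),t(u,v,w))\in R$, and the reversed path has the inverse turn. For each $v$ there is a map $\ell$ from its neighbours to $L$, constant if $v$ is plain, with $\lambda(u,v,w)=\ell(u)^{-1}\ell(w)$. The map $\ell$ is not part of the data.
\end{enumerate}
\end{defn}

If $v$ lies strictly between $x$ and $y$, the turn at $(x,v,y)$ is the turn at $v$ along the path from $x$ to $y$. Extend $c$ to all pairs by $c(x,x)=1$ and
\begin{equation}\label{eq:path}
c(x,y)=c(x,v)\,t(x,v,y)\,c(v,y)\qquad\text{for $v$ strictly between $x$ and $y$.}
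\end{equation}
Thus $c(x,y)$ is the product of the gains and turns along the path. An \emph{embedding} is an injection preserving medians, colours, $c$ and turns. It may send edges to longer paths. Every non-empty subset closed under medians is again a labelled tree.

Put $A_x=A$ if $x$ is marked, and $A_x=\{1\}$ if $x$ is plain. Then
\begin{equation}\label{eq:tri}
c(x,y)c(y,z)\in K\,A_x\,c(x,z)\,A_z\qquad\text{whenever $y$ is plain.}
\end{equation}
This is clear if two of the vertices coincide. If the median $v$ of $x,y,z$ is one of them, it follows from \eqref{eq:path}, since turns at plain vertices lie in $1\times K$. Otherwise $c(x,y)c(y,z)c(z,x)$ is conjugate to $t(x,v,y)t(y,v,z)t(z,v,x)$. This lies in $K$, because the corresponding product of $\lambda$'s is $1$.

\begin{lem}
Labelled trees have the amalgamation property.
\end{lem}
\begin{proof}
Every extension is a sequence of steps that subdivide an edge or add a leaf. It suffices to amalgamate two such steps, adding vertices $w$ and $w'$, by performing both. New labels are needed in only two cases.

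Suppose that $w$ and $w'$ subdivide the same edge $uv$. Put them in the order $u,w,w',v$, keep their turns $t_w$ and $t_{w'}$, and set $c(w,w')=t_w^{-1}c(u,w)^{-1}c(u,w')$. Then $c(u,w')$ is preserved. So is $c(w,v)$, since
\[
c(w,w')\,t_{w'}\,c(w',v)=t_w^{-1}c(u,w)^{-1}c(u,v)=c(w,v).
\]

Suppose that $w$ and $w'$ are leaves at the same vertex $v$. If $v$ has an old neighbour $u$, set $\lambda(w,v,w')=\lambda(w,v,u)\lambda(u,v,w')$, and otherwise set it to $1$. Since $R$ projects onto $L$, we can choose a matching $t(w,v,w')$.
\end{proof}

Call a directed union $M$ of labelled trees \emph{rich} if every embedding of a labelled tree into $M$ extends to every larger labelled tree. The labels range over compact sets and satisfy closed conditions, and $n$ vertices generate at most $2n$ under medians. So ultraproducts, with ultralimits of the labels, let us amalgamate a finite extension with any directed union. A union of a chain then gives a rich $M$.

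\subsection{The theory}
View a rich $M$ as a structure with a vertex sort and a group sort $G$. The language has the median, the colours, the function $c$, the group operation, and predicates for a countable basis $(U_n)$ of $G$. Fix a countable $M_0\prec M$, and add constants for the group elements of $M_0$.

By back-and-forth, the truth of a formula at given vertices and group elements depends only on those group elements and on the labelled tree generated by the vertices. Once the values of the constants are fixed, it does not depend on the choice of the rich $M$.

The predicates $U_n$ give each element of the group sort of $\C$ a standard part in $G$, which is a continuous function of its type. Let $\bar c(x,y)\in G$ be the standard part of $c(x,y)$.

\begin{prop}\label{prop:T}
There is a complete theory $T$ in this language, with standard parts as above, in whose monster model the following hold.
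\begin{enumerate}
\item[(a)] The vertices of each colour form a complete type. For each pair of colours, $\bar c$ takes every value in $G$.
\item[(b)] $\bar c(y,x)=\bar c(x,y)^{-1}$, and $\bar c$ satisfies \eqref{eq:tri}.
\item[(c)] If $x,y$ are marked and $\bar c(x,y)\in A^n$, then $d(x,y)\le n+2$.
\item[(d)] Suppose that $L$ is trivial. If two finite tuples have the same type and begin with the same vertex, then their distance is at most $2$.
\end{enumerate}
\end{prop}
\begin{proof}
We first arrange that definable subsets of $G$ have the Baire property. Fix a real coding $G$, $L$, $R$ and $(U_n)$. The second sentence of (a) says, by compactness, that each $U_n$ is met by $c$. The other conditions say that all types satisfy certain Borel conditions, by Fact \ref{fac:basic}(1). So the existence of $T$ is a $\Sigma^1_2$ statement about the code, and by Shoenfield absoluteness we may prove it in a forcing extension. By Shelah \cite{Sh}, there is a forcing extension in which every set of reals that is ordinal definable from a real has the Baire property. We work there, with $G$, $L$ and $R$ reinterpreted, and let $T=\operatorname{Th}(M)$ for a rich $M$.

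Part (a) follows from richness and compactness. Part (b) holds in $M$ and is a closed condition on types.

For (c), let $\theta(x,y)$ be thick. Let $\Theta$ be the set of $g\in G$ such that $\theta$ holds in $M$ of some, equivalently every, pair of distinct marked vertices with $c(x,y)=g$. This set is symmetric. It is definable from a real, so it has the Baire property. We test $\theta$ on paths $x_0,x_1,\dots$ of marked vertices.

Given $(l,a)\in R$, take all gains to be $a$ and all turns to be $(l,a)^{-1}$. Then $c(x_i,x_j)=a$ for all $i<j$. By thickness $a\in\Theta$, so $A\subseteq\Theta$.

Given $g_0,g_1,\dots\in G$, take the gains $g_i^{-1}g_{i+1}$ and trivial turns. Then $c(x_i,x_j)=g_i^{-1}g_j$. So sequences with $g_i^{-1}g_j\notin\Theta$ for all $i<j$ have bounded length, and finitely many translates of $\Theta$ cover $G$. By Pettis's theorem, $\Theta\Theta$ contains an open neighbourhood $U$ of $1$.

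Suppose that $x,y\in M$ are distinct and marked, with $c(x,y)\in A^nU\subseteq\Theta^{n+2}$. Subdivide the edge $xy$ into $n+2$ edges, with marked vertices, gains in $\Theta$ and trivial turns. By richness, $\theta^{n+2}(x,y)$ holds. It also holds when $x=y$. Now if $\bar c(x,y)\in A^n$ in $\C$, then $c(x,y)$ satisfies some predicate $U_k\subseteq A^nU$, so $\theta^{n+2}(x,y)$ holds. Fact \ref{fac:basic}(1) gives (c).

For (d), let $\bar a,\bar b$ be the tuples. We may assume that their vertices are closed under medians, and we consider only tuples with the same coloured tree shape. The \emph{label} of such a tuple lists its group coordinates and the values of $c$ on its vertices. Since $L$ is trivial, the label determines the labelled tree, by \eqref{eq:path}. Call two tuples \emph{joined} if they begin with the same vertex $x$, and for all other vertices $v$ of the first and $v'$ of the second, $x$ lies strictly between $v$ and $v'$ and $t(v,x,v')=1$. This is a first-order condition.

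Let $\theta$ be thick. Whether $\theta$ holds of a joined pair depends only on the two labels, so $\theta$ induces a definable symmetric relation $\theta'$ on labels. Every finite list of labels is realized by pairwise joined tuples, so $\theta'$ is thick on the definable set of labels. Hence there are finitely many labels $h_i$ such that every label is $\theta'$-related to one of them. We can choose the $h_i$ in $M_0$, so they are named by constants.

Since $\bar a$ and $\bar b$ have the same type, their labels are $\theta'$-related to the same $h_i$. By richness, $T$ says that some tuple with label $h_i$ is joined to both $\bar a$ and $\bar b$. So $\theta^2(\bar a,\bar b)$ holds.
\end{proof}

\subsection{Proofs of the remaining theorems}
Let $T$ be given by Proposition \ref{prop:T}. Fix a countable model $M'$ of $T$ and a plain vertex $x_0\in M'$.

\begin{proof}[Proof of Main Theorem \ref{B}]
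One direction is Proposition \ref{prop:rep}. For the other, let $P$ be the set of marked vertices, which is a complete type. By (a), $\chi(\tp(y/M'))=\bar c(x_0,y)$ defines a continuous map of $P_{M'}$ onto $G$. We claim that for $y,y'\in P$,
\begin{equation}\label{eq:final}
y\equiv_Ly'\iff\bar c(x_0,y)H=\bar c(x_0,y')H .
\end{equation}
If the right side holds, then (b) gives $\bar c(y,y')\in H$, and (c) gives $y\equiv_Ly'$. For the converse we may assume that $y$ and $y'$ have the same type over some model. Take a plain $x$ in that model, so that $\bar c(x,y)=\bar c(x,y')$. Since $K$ lies in the normal subgroup $N_0\le H$, (b) gives
\[
\bar c(x_0,y)H=\bar c(x_0,x)\bar c(x,y)H=\bar c(x_0,y')H .
\]
So $\chi$ and a Borel section of $\chi$ show that $\eL\rest P\sim_BG/H$.

By \eqref{eq:final}, a KP strong type in $P$ is the $\chi$-preimage of a non-empty closed union of cosets of $H$. If $H$ is dense, this union is $G$, so $P$ is a single KP strong type.
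\end{proof}

\begin{proof}[Proof of Main Theorem \ref{C}]
Every Lascar group has the stated form, topologically by \cite{KR} and in Borel cardinality by Proposition \ref{prop:graph}.

Conversely, given $G$ and $N$, take $L$ trivial and $H=N$. By (b), $\bar c(x,y)\bar c(y,z)\in\bar c(x,z)N$ whenever $y$ is plain. So $\rho(\sigma)=\bar c(x_0,\sigma x_0)N$ is a homomorphism $\Aut(\C)\to G/N$, and it is onto by (a). For the same reason, $\bar c(x_0,\sigma y)N=\rho(\sigma)\bar c(x_0,y)N$ for every vertex $y$.

Fix a marked $y\in M'$. By \eqref{eq:final}, $\ker\rho$ is the stabilizer of $[y]_L$, so it contains $\Autf(\C)$. Let $\sigma\in\ker\rho$. After composing $\sigma$ with an element of $\Autf(\C)$, we may assume that $\sigma y=y$. Let $m$ enumerate $M'$, starting with $y$. By (d) and Fact \ref{fac:basic}(1), we have $d(m,\sigma m)\le2$, so $\sigma\in\Autf(\C)$. Thus $\rho$ induces an isomorphism $\Gal_L(T)\to G/N$.

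This isomorphism lifts to the map $S_m(M')\to G$ given by $\tp(\sigma m/M')\mapsto\bar c(x_0,\sigma x_0)$. The lift is a continuous surjection of compact metrizable spaces, so it is a quotient map and has a Borel section. Hence the isomorphism is a homeomorphism, and $\Gal_L(T)\sim_BG/N$.
\end{proof}

\end{document}
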